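\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\chip}{\chi_{\rm per}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}

\title[Saddle exponents and the Fatou set]{Saddle Exponents and the Fatou Set in Polynomial Diffeomorphisms of $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

A polynomial diffeomorphism of $\C^2$ with positive entropy is conjugate to a composition $f$ of generalized H\'enon maps $(x,y)\mapsto(p_j(x)-a_jy,x)$, see \cite{FM}. Let $d\ge2$ be its degree and $\delta$ its constant Jacobian. Passing to the inverse if necessary, we assume throughout that $|\delta|\le1$, and we call $f$ \emph{dissipative} if $|\delta|<1$. The points with bounded forward/backward orbits form the sets $K^\pm$, and we write $K=K^+\cap K^-$, $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The rates of escape are the Green functions $G^\pm=\lim d^{-n}\log^+|f^{\pm n}|$.

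When $f$ is hyperbolic, the interior of $K^+$ is the union of the basins of finitely many sinks \cite{BS1}. This fails in general, and in ways that are impossible for polynomials of one variable: there may be infinitely many sinks (Buzzard \cite{Bu}), and there may be wandering Fatou components (Berger--Biebler \cite{BB}). One would like to know how little hyperbolicity suffices to exclude these phenomena.

In one variable there are two principal weakenings of hyperbolicity. The first is semi-hyperbolicity \cite{CJY}. Its counterpart in $\C^2$ is the quasi-expansion of Bedford and Smillie \cite{BS8}, developed further by Bedford, Guerini and Smillie \cite{BGS}. Quasi-expansion allows tangencies, but it imposes a uniform bound on the folding of unstable manifolds. The second and much weaker notion is the topological Collet--Eckmann condition. Przytycki, Rivera-Letelier and Smirnov \cite{PRS} proved that it can be read from the multipliers of the repelling cycles. For polynomials it is also a property of the Green function; see \cite{GS} and \cite{R}. The purpose of this paper is to carry this second level of the theory to $\C^2$.

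If $p$ is a saddle of period $n$ with unstable multiplier $\mu$, put $\chi(p)=\frac1n\log|\mu|$, and let
\[
\chip=\inf\{\chi(p): p \text{ is a saddle}\}.
\]
For an ergodic invariant probability measure $\nu$, let $\chi(\nu)$ be its larger Lyapunov exponent.

\begin{mainthm}\label{thm:1}
If $f$ is dissipative, the following are equivalent.
\begin{itemize}
\item[$(i)$] $\chip>0$.
\item[$(ii)$] The exponents $\chi(\nu)$ of the ergodic measures on $J$ have a positive lower bound.
\item[$(iii)$] There is $\alpha>0$ such that on each compact subset of $\C^2$ we have $G^+\ge c\,\dist(\cdot,K^+)^\alpha$ for some $c>0$.
\item[$(iv)$] There is $\alpha>0$ such that for each compact $X\subset J^+$ there is $c>0$ with $\sup_{B(z,r)}G^+\ge cr^\alpha$ for all $z\in X$ and $r\le1$.
\end{itemize}
If $|\delta|=1$, the same holds once we add to $(i)$ the requirement that no ergodic measure on $J$ has a zero exponent.
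\end{mainthm}

\begin{mainthm}\label{thm:2}
Suppose that $f$ satisfies the conditions of Theorem \ref{thm:1}. Then:
\begin{itemize}
\item[$(i)$] $f$ has finitely many sinks, and $\Int K^+$ is the union of their basins. In particular there are no wandering components, no rotation domains and no semi-parabolic basins.
\item[$(ii)$] Every compact subset of $J^+$ has upper box dimension less than $4$. In particular $J^+$ has zero volume.
\end{itemize}
\end{mainthm}

Thus a dissipative map with a wandering component, with infinitely many sinks, or with $\vol J^+>0$ must have saddles of arbitrarily small exponent.

Nothing is assumed here about tangencies or about the geometry of invariant manifolds. Quasi-expanding maps satisfy $\chip>0$. Since $\chip$ is upper semicontinuous in $f$, so does any limit of such maps, of fixed degree, with a common expansion constant. Beyond the hyperbolic case, the closest earlier result on the Fatou set is due to Lyubich and Peters \cite{LP}, who exclude wandering components when $|\delta|<d^{-2}$ and $J$ has a dominated splitting. Their hypothesis allows semi-parabolic points but forbids tangencies. We do not prove that $\chip>0$ implies density of saddles in $J$, and we do not construct examples that fail to be quasi-expanding. We also do not know whether the extra requirement for $|\delta|=1$ is needed.

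The proof in \cite{PRS} depends on the finiteness of the critical set, which has no analogue here. We replace it with potential theory. Typical points of a hyperbolic measure admit plurisubharmonic barriers on $K$ (\S\ref{sec:bar}). The barriers force harmonic measure on a slice of $\{G^+<d^{-n}\}$ to follow the orbit of its base point, and an estimate of Yomdin type (\S\ref{sec:cov}) shows that such orbits fold only subexponentially often. This lets us move a slowly escaping ball, first vertically and then horizontally, onto a homoclinic orbit of small exponent (\S\ref{sec:main}). Zero exponents are treated in \S\ref{sec:zero}. Theorem \ref{thm:1} is proved in \S\ref{sec:char}, and Theorem \ref{thm:2} in \S\ref{sec:cons}.

\section{Crossings and periodic points}\label{sec:cross}

We use the following facts from \cite{FM,BS1,FS}. The functions $G^\pm$ are plurisubharmonic (psh) and locally H\"older continuous, say with exponent $\beta$. They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. Since $|\delta|\le1$, we have $K\cap J^+=J$. The sets $\cB(t)=\{G^+<t,\ G^-<t\}$ are bounded and form a basis of neighborhoods of $K$. We put
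\[
P_n(t)=\bigcap_{j=0}^nf^{-j}\cB(t)=\{G^-<t,\ d^nG^+<t\}.
\]
By \cite[\S9]{BLS} (see also \cite[Lemma 5.1]{DL}), a holomorphic disk on which $G^+$ is not harmonic has a transverse intersection with the stable manifold of every saddle. The same is true for $G^-$ and unstable manifolds.

We write $\D_r=D(0,r)\subset\C$ and $\D=\D_1$. If $D$ is a disk, $2D$ is the concentric open disk of twice the radius. The Riesz measure of a subharmonic function $u$ is $\lambda_u=\frac1{2\pi}\Delta u$. Unless we say otherwise, $C$ and $c$ are positive constants depending only on $f$ and on the choices made in the rest of this section.

\subsection*{A chart} Fix a saddle $p$. Choose holomorphic coordinates $[x,y]$, defined near $\overline{\D}_3\times\overline{\D}_3$, on a small neighborhood of $p$ in $\cB(1)$, with $W^u_{\rm loc}(p)=\{y=0\}$ and $W^s_{\rm loc}(p)=\{x=0\}$. After linearizing on the stable axis and on the normal bundle of the unstable axis, we may assume that the second component of the return map is
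\begin{equation}\label{eq:normal}
\text{const}\cdot y\,(1+O(xy)).
\end{equation}

Beurling's estimate \cite{GM} gives an absolute constant $\kappa<1/10$ with the following property. If a simply connected domain $H\subset\D_{1/2}$ contains $t_0$ and omits $t_1$, where $|t_0|,|t_1|\le\kappa$, then $\partial H\cap\partial\D_{1/2}$ has harmonic measure at most $1/8$ at $t_0$. Fix $t_*\in\D_\kappa$ and $0<\kappa'\le\kappa$ such that $G^+[t_*,y]>0$ for $|y|\le\kappa'$.

A \emph{horizontal crossing} is a holomorphic map $\D_2\ni x\mapsto[x,\omega(x)]$ with $|\omega|\le\kappa'/2$. \emph{Vertical crossings} $y\mapsto[\xi(y),y]$ are defined symmetrically.

\subsection*{Global constants} Choose $R'\ge R$ such that $\cB(1)\subset\D_R\times\D_R$ and $G^-(w,R')\ge1$ for $|w|\le R$. In the coordinates of $\C^2$ we set
\begin{equation}\label{eq:vert}
\gamma_w(t)=(w,R't/\kappa),\qquad |w|\le R,\quad t\in\D.
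\end{equation}
Fix $b=d^{k_0}\ge2$ such that these disks lie in $\cB(b/2)$. Let $\mathbb B$ be a closed ball containing all points within distance $1$ of $\cB(b)$, and let $\Lambda\ge2$ be a Lipschitz constant for $f^{\pm1}$ on $\mathbb B$. Fix $0<\tau_0\le1$ so that $G^\pm$ oscillate by at most $1/4$ on subsets of $\mathbb B$ of diameter $\tau_0$.

\subsection*{A horseshoe} Let $\cH$ be the set of holomorphic functions $\omega$ on $\D$ with $|\omega|\le\kappa'$. We identify $\omega$ with its graph $\{[x,\omega(x)]\}$. The saddle $p$ has a transverse homoclinic point. The usual horseshoe construction therefore gives a multiple $\ell$ of the period of $p$ and two graph transforms $T_0,T_1:\cH\to\cH$, where $T_0$ is the local one at $p$, such that:
\begin{itemize}
\item $f^{-\ell}$ maps the graph of $T_i\omega$ into the part of the graph of $\omega$ over $\D_{1/2}$;
\item $\sup_\D|T_i\omega-T_i\omega'|\le\frac12\sup_{\D_{1/2}}|\omega-\omega'|$, and $T_0(0)=0$;
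\item the graphs of $T_0\omega$ and $T_1\omega'$ are at distance at least $c$.
\end{itemize}
For a word $I\in\{0,1\}^m$, put $T_I=T_{I_1}\circ\cdots\circ T_{I_m}$ and $\omega_I=T_I(0)$. Iterating backward to the first symbol where two words differ, we find $0<\theta<1$ with
\begin{equation}\label{eq:sep}
|\omega_I-\omega_{I'}|\ge\theta^m\ \text{ on }\D,\qquad I\ne I'\in\{0,1\}^m.
\end{equation}
Let $s$ be the stable eigenvalue of $Df^\ell(p)$. Along an orbit that stays in the chart for $m$ returns, $|xy|$ is exponentially small in $m$. Hence \eqref{eq:normal} gives $\vartheta\in(1/2,1)$ with
\begin{equation}\label{eq:straight}
|T_0^m\omega-s^m\omega(0)|\le C|s|^m\vartheta^m\ \text{ on }\D,\qquad\omega\in\cH.
\end{equation}
Let $E$ be the set of limits $\lim_m\omega_{I_1\dots I_m}(0)$, taken over all infinite words. It is the slice of the horseshoe by $W^s_{\rm loc}(p)$, and it satisfies $0\in E$ and $sE\subset E$. By Koebe's theorem, nested cylinders of $E$ of consecutive generations have comparable diameters. Thus $E$ is uniformly perfect.

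\begin{lemma}\label{lem:capture}
Let $\varphi:\D\to\{G^+<1,\ G^-<b\}$ be holomorphic, let $u=G^+\circ\varphi$, and suppose that $\lambda_u(\overline{\D}_{1/2})\ge1/\Theta$, where $\Theta\ge2$. Then there are $0\le k\le C\log\Theta$ and a univalent map $h:\D_2\to\D$ with $|h'(0)|\ge\Theta^{-C}$ such that $f^k\circ\varphi\circ h$ is a horizontal crossing.
\end{lemma}

\begin{proof}
By repeatedly selecting a dyadic subsquare of largest mass, we find a point $t\in\overline{\D}_{1/2}$ with $\lambda_u(D(t,r))\ge cr^2/\Theta$ for all $r\le1/4$. As $t$ is in the support of $\lambda_u$, we have $u(t)=0$. For $j\ge2$ let $M_j$ be the maximum of $u$ on $\overline D(t,2^{-j})$. Jensen's formula gives $c4^{-j}/\Theta\le M_j<1$. So there is $j\le C\log\Theta$ with $M_{j+1}\ge M_j/8$. Choose $k'\le C\log\Theta$ with $1/d\le d^{k'}M_j<1$. Then $\zeta\mapsto f^{k'}\varphi(t+2^{-j}\zeta)$ belongs to the compact family $\mathcal F$ of holomorphic maps $\psi:\D\to\{G^+\le1,\ G^-\le b\}$ satisfying
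\[
G^+\psi(0)=0,\qquad \max_{|\zeta|\le1/2}G^+\psi(\zeta)\ge\frac1{8d}.
\]

If $\psi\in\mathcal F$, then $G^+\circ\psi$ is not harmonic, so $\psi$ meets $W^s(p)$ transversally. By the inclination lemma, some iterate of $\psi$ maps a relatively compact domain biholomorphically onto a graph over $\D_{5/2}$ of height less than $\kappa'/4$. For all maps near $\psi$, the same iterate then contains a horizontal crossing, with a uniform lower bound on the derivative of the reparametrization. Finitely many such neighborhoods cover $\mathcal F$, which proves the lemma.
\end{proof}

A crossing can be closed up into a periodic orbit, provided that it persists on a tube.

\begin{lemma}\label{lem:close}
There is $c_0>0$ with the following property. Let $\omega_*\in\cH$, $N\ge1$, $0<\sigma\le1$, and let $h:\D_2\to\D$ be univalent. Put
\[
F(x,y)=f^N[h(x),\omega_*(h(x))+y].
\]
Suppose that $F(\cdot,0)$ is a horizontal crossing and that $F(x,y)\in\mathbb B$ for $|x|\le3/2$, $|y|\le\sigma$. Suppose also that a word $I$ of length $m\ge1$ satisfies $|T_I\omega-\omega_*|\le c_0\sigma$ for all $\omega\in\cH$. Then
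\[
\chip\le\frac1N\Big(Cm+\log\frac1{|h'(0)|}\Big).
\]
\end{lemma}

\begin{proof}
For $\omega\in\cH$ consider the curve $\Gamma(x)=f^N[h(x),T_I\omega(h(x))]$, $|x|\le3/2$. If $c_0$ is small, the Schwarz lemma shows that both chart coordinates of $\Gamma$ are within $\kappa'/2$ of those of $F(\cdot,0)$. By Rouch\'e's theorem, $\Gamma$ maps a subdomain of $\D_{5/4}$ onto the graph of an element $\mathcal T\omega\in\cH$. The map $\mathcal T$ is continuous for locally uniform convergence, and $\cH$ is compact and convex. So $\mathcal T$ fixes a graph.

This graph is mapped by $f^{-N-\ell m}$ into a relatively compact part of itself. It therefore contains a fixed point of $f^{N+\ell m}$ with a multiplier $|\mu|>1$, and this point is a saddle because $|\delta|\le1$. On $\D_{5/4}$ we have $|\Gamma'|\le C$ and, by Koebe's theorem, $|h'|\ge c|h'(0)|$. Hence $|\mu|\le C\Lambda^{\ell m}/|h'(0)|$.
\end{proof}

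\section{Coverings by disks}\label{sec:cov}

This section contains a holomorphic version of Yomdin's estimate \cite{Y}. It does not use the Jacobian, so it applies equally to $f^{-1}$.

\begin{lemma}\label{lem:schottky}
There is an absolute constant $C_0\ge1$ with the following property. If $\varphi:\D\to\C^2$ is holomorphic and $|\varphi|\le M$, where $M\ge3$, then the set $Y=\{|t|\le1/2:|\varphi(t)|\le1\}$ is covered by at most $C\log^2M$ disks $D$ such that $2D\subset\D$ and $|\varphi|\le C_0$ on $2D$.
\end{lemma}

\begin{proof}
Assume $Y\ne\emptyset$. Let $Z\subset\overline{\D}_{3/4}$ be the set where some coordinate of $\varphi$ equals $2$ or $3$. By Jensen's formula, $\#Z\le C\log M$. For $t\in Y$ put $\varrho(t)=\min(\dist(t,Z),1/4)$. Cauchy's estimate gives $\varrho(t)\ge c/M$, and Schottky's theorem gives $|\varphi|\le C_0$ on $D(t,\varrho(t)/2)$. The points of $Y$ for which $\varrho(t)$ lies in a given dyadic interval are covered by $C(1+\#Z)$ of the disks $D(t,\varrho(t)/4)$, and only $C\log M$ intervals occur.
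\end{proof}

\begin{proposition}\label{prop:cover}
For each $\eta>0$ there are $r,\e_0>0$ such that the following holds for every $\tau>0$ and all $n\ge n(\eta,\tau)$. Let $z_0,\dots,z_n\in\C^2$, and let $S\subset P_n(b)$ consist of points $\zeta$ with $|f^j\zeta-z_j|\le r$ for all but at most $\e_0n$ indices $j\in[0,n]$. Let $k\ge0$, and let $\gamma:\D\to\cB(b)$ be holomorphic. Then the set $\{|t|\le1/2:f^k\gamma(t)\in S\}$ is covered by at most $\Lambda^{2k}e^{\eta n}$ disks $D$ such that
\[
2D\subset\D\quad\text{and}\quad\diam f^j\gamma(2D)\le\tau\ \text{ for }0\le j\le n+k.
\]
\end{proposition}

\begin{proof}
Let $L$ be a large integer, $M=3C_0\Lambda^L$ and $r=1/M$. We first fix the set of exceptional indices and cover the corresponding points, discarding at each stage the disks that contain none of them. Call $D$ \emph{small at time $j$} if $\diam f^{k+j}\gamma(2D)\le2C_0r$ and all earlier images of $2D$ have diameter at most $1$.

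We begin with $Cr^{-2}\Lambda^{2k}$ disks that are small at time $0$. If $D$ is small at time $j-L$, then the next $L$ images of $2D$ have diameter at most $2C_0r\Lambda^L\le1$. If $j$ is exceptional, we cover $D$ by $CM^2$ disks that are small at time $j$. If it is not, we apply Lemma \ref{lem:schottky} to $(f^{k+j}\gamma-z_j)/r$ on $2D$, and $C\log^2M$ disks suffice. After the last multiple of $L$, we subdivide once more to obtain diameters at most $\tau$. Summing over the exceptional sets, the number of disks is at most
\[
C(r,\tau)\,\Lambda^{2k}\,(C\log^2M)^{n/L}\,(CM^2)^{\e_0n}\sum_{i\le\e_0n}\binom{n+1}i .
\]
Since $\log M=O(L)$, it suffices to take first $L$ large, then $\e_0$ small, and then $n$ large.
\end{proof}

\section{Plurisubharmonic barriers}\label{sec:bar}

\begin{lemma}\label{lem:barrier}
Let $\nu$ be an ergodic measure with $\chi=\chi(\nu)>0$, and let $r,\e>0$. For $\nu$-almost every $z$ there is a continuous psh function $\phi$ on a neighborhood of $K$ such that $0\le\phi\le1$, $\phi(z)>1-\e$, and $\phi=0$ outside $B(z,r/2)$.
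\end{lemma}

\begin{proof}
The other exponent of $\nu$ is $\log|\delta|-\chi<0$. Given a small $\eta>0$, take complex affine Lyapunov charts $(x,y)$ centered at the points $f^jz$, as in \cite{KM} and \cite[\S2]{BLS}. They are uniformly Lipschitz as maps into $\C^2$. They come with bidisks $Q_j$ of radii $r_j\le1$, where $e^{-\eta}\le r_{j+1}/r_j\le e^\eta$, and we may shrink them so that $Q_0\subset B(z,r/2)$. On the doubled bidisks $f$ is as $C^1$-close as we wish to a diagonal map with the exponents of $\nu$. In particular it is $e^{\chi+\eta}$-Lipschitz, and the backward graph transform contracts distances between vertical graphs of slope at most $1/2$ by the factor $e^{-\chi+\eta}$.

No disk through a typical point and tangent to its unstable direction is contained in $K^+$, since otherwise Cauchy's estimate would contradict $\chi>0$. By recurrence there is $c_z>0$ such that, for infinitely many $n$, we have $r_n\ge c_z$ and the local unstable manifold of $f^nz$ contains a point $q=(q_1,q_2)$ with $|q_1|\le r_n/2$ and $G^+(q)\ge c_z$.

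Pull the line $\{x=q_1\}$ back to a vertical graph $x=\xi(y)$ in $\overline Q_0$. This graph is within $e^{-(\chi-\eta)n}$ of the local stable manifold of $z$, and $f^n$ maps it to within $o(1)$ of $q$. If a point of $\overline Q_0$ satisfies $|x-\xi(y)|\le e^{-(\chi+2\eta)n}$, its $j$-th iterate is within $e^{-\eta n}e^{-(\chi+\eta)(n-j)}=o(r_j)$ of that of $(\xi(y),y)$. Its $n$-th iterate is therefore near $q$, and it escapes. So for large $n$ the pluriharmonic function
\[
\phi^+(x,y)=\frac{-\log|x-\xi(y)|}{(\chi+3\eta)n}
\]
is defined and less than $1$ near $K\cap\overline Q_0$. Moreover $\phi^+(z)\ge(\chi-\eta)/(\chi+3\eta)$, while $\phi^+=O(1/n)$ near $\{|x|=r_0\}$.

Using $f^{-1}$, we obtain a similar function $\phi^-$, which is small near $\{|y|=r_0\}$. When $\eta$ is small and the times are large, the function $\max(\phi^++\phi^--1-\e/2,\,0)$ exceeds $1-\e$ at $z$ and vanishes near $\partial Q_0$. We extend it by zero.
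\end{proof}

\begin{proposition}\label{prop:weight}
Suppose that $\chi(\nu)>0$ for every ergodic measure on $J$, and let $r,\e>0$. There are an open neighborhood $\cN$ of $J$ and $0<\tau\le\tau_0$ such that the following holds for all large $n$. If $f^jz\in\cN$ for all but at most $\e n$ indices $j\in[0,n]$, then there is a continuous psh function $\Phi:P_n(b)\to[0,1]$ such that:
\begin{itemize}
\item[(a)] $\Phi(z)\ge1-4\e$, provided that $z\in P_n(b)$;
\item[(b)] every $\zeta\in P_n(b)$ satisfies $|f^j\zeta-f^jz|\le r$ for at least $n\Phi(\zeta)$ indices $j\in[0,n]$;
\item[(c)] $|\Phi(\zeta)-\Phi(\zeta')|\le\e$ whenever $|f^j\zeta-f^j\zeta'|\le\tau$ for $0\le j\le n$.
\end{itemize}
\end{proposition}

\begin{proof}
Take the union of the open sets $\{\phi>1-\e\}$ over all functions $\phi$ as in Lemma \ref{lem:barrier}. This union has full measure for every invariant measure on $J$. These measures form a compact set, so there are finitely many such functions $\phi_i$ for which $O=\bigcup\{\phi_i>1-\e\}$ has measure greater than $1-\e$ for all of them. Passing to limits of empirical measures, we find $L$ such that every orbit segment of length $L$ in $J$ has more than $(1-\e)L$ points in $O$. The same then holds for segments starting in a neighborhood $\cN$ of $J$. For $z$ as in the statement, it follows that $f^jz\in O$ for all but $2\e n+O(L)$ indices.

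The $\phi_i$ are defined on a common compact neighborhood of $K$. For some fixed $j_0\ge1$, this neighborhood contains $f^jP_n(b)$ whenever $j_0\le j\le n-j_0$. For each such $j$ with $f^jz\in O$, choose $i(j)$ with $\phi_{i(j)}(f^jz)>1-\e$, and put
\[
\Phi=\frac1n\sum_j\phi_{i(j)}\circ f^j.
\]
Properties (a) and (b) are immediate, and (c) follows from uniform continuity of the $\phi_i$.
\end{proof}

\section{Escape of small balls}\label{sec:main}

The next lemma turns a disk with bounded iterates into a crossing. It does not require the disk to meet $J^+$. The new disk may lie far from the old one, but its size is controlled.

\begin{lemma}\label{lem:sweep}
Let $\gamma:\D\to\cB(b)$ be holomorphic, let $N\ge0$, and put $u=d^NG^+\circ\gamma$. Suppose that $|t_0|,|t_1|\le\kappa$ and
\[
u(t_0)\le1/2,\qquad u<1\text{ on }D(t_0,\varrho),\qquad u(t_1)\ge1.
\]
Let $v\le1$ be continuous and subharmonic on $\{u<1\}$, with $v(t_0)\ge1-\e$. Suppose that
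\[
Y=\{|t|<1/2:\ u(t)<1,\ v(t)>1-16\e\}
\]
is covered by at most $\Theta$ disks $D$ with $2D\subset\D$ and $\diam f^N\gamma(2D)\le\tau_0$, where $\Theta\ge2$.

Then one of these disks meets $Y$, satisfies $2D\subset\{u<1\}$, and admits a univalent map $h:\D_2\to2D$ with $|h'(0)|\ge\varrho\,\Theta^{-C}$ such that $f^{N+k}\circ\gamma\circ h$ is a horizontal crossing for some $0\le k\le C\log\Theta$.
\end{lemma}

\begin{proof}
Let $H$ be the component of $\{u<1\}\cap\D_{1/2}$ containing $t_0$. It is simply connected by the maximum principle, and it contains $D(t_0,\varrho)$ because $\varrho\le2\kappa$. Let $g$ be its Green function, and let $\hat u$ be the harmonic extension of $u|_{\partial H}$. Then
\[
\int_Hg(\cdot,t)\,d\lambda_u(t)=\hat u-u\le1,
\]
and $\hat u(t_0)\ge7/8$ by the choice of $\kappa$. Since $f^N\gamma(H)\subset\mathbb B$, the Schwarz lemma gives a constant $A$, depending only on $f$, such that $u\le3/4$ on the curve $\{g(t_0,\cdot)=A\}$. Averaging over this curve with respect to harmonic measure, we see that the measure
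\[
\lambda'=\min\big(g(t_0,\cdot),A\big)\,\lambda_u|_H
\]
has mass at least $1/8$.

Let $Z\subset H\setminus Y$ be compact. The Green potential of $\lambda_u|_Z$ is at most $1$, is harmonic off $Z$, and tends to $0$ at $\partial H$. The function $(1-v)/(16\e)$ is nonnegative, superharmonic, and at least $1$ on $Z$, so it dominates this potential. Evaluating at $t_0$ gives $\lambda'(Z)\le1/16$. Hence $\lambda'(Y)\ge1/16$, and some disk $D=D(t',r_1)$ of the covering satisfies
\begin{equation}\label{eq:mass}
\lambda'(D\cap Y)\ge\frac1{16\Theta}.
\end{equation}

As $\lambda_u$ is carried by $\{u=0\}$, we have $u\le1/4$ on $2D$. Let $r_2\ge2r_1$ be the largest radius with $D(t',r_2)\subset\{u<1\}$. By the Schwarz lemma and H\"older continuity, $u\le C(r_1/r_2)^\beta$ on $D(t',3r_1/2)$. Therefore $\lambda_u(D)\le C(r_1/r_2)^\beta$. Comparing with \eqref{eq:mass}, we obtain
\[
\lambda_u(D)\ge c/\Theta,\qquad r_1\ge r_2\Theta^{-C},\qquad g(t_0,t)\ge c/\Theta\ \text{ for some }t\in D\cap H.
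\]
The conformal radius of $H$ at $t_0$ is at least $\varrho$. So by Koebe's theorem the last inequality gives $\dist(t,\partial H)\ge c\varrho\Theta^{-2}$. Since $\dist(t,\partial H)\le2r_2$, we conclude that $r_1\ge\varrho\Theta^{-C}$. Now apply Lemma \ref{lem:capture} to $f^N\gamma$ on $2D$.
\end{proof}

Lemmas \ref{lem:capture} and \ref{lem:sweep} also hold for $f^{-1}$, with $G^-$ and vertical crossings. We come to the main estimate of the paper.

\begin{theorem}\label{thm:escape}
Suppose that $\chip>0$ and that $\chi(\nu)>0$ for every ergodic measure on $J$. Then there are $\eta,\e>0$ and an open neighborhood $\cN$ of $J$ such that, for all large $n$,
\[
B(z,e^{-\eta n})\not\subset P_n(1/2)
\]
whenever $f^jz\in\cN$ for all but at most $\e n$ indices $j\in[0,n]$.
\end{theorem}

\begin{proof}
Let $0<\eta\le1$. Take $r,\e_0$ from Proposition \ref{prop:cover}, valid for both $f$ and $f^{-1}$. Put $\e=\e_0/3000$, and take $\cN,\tau$ from Proposition \ref{prop:weight}. Suppose that the conclusion fails for arbitrarily large $n$. We will show that $\chip\le C\eta$, with $C$ independent of $\eta$. For small $\eta$ this is a contradiction.

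Fix such a large $n$, the corresponding point $z$, and its function $\Phi$. By (b), Proposition \ref{prop:cover} applies to
\[
S=\{\zeta\in P_n(b):\Phi(\zeta)\ge1-2000\e\},
\]
and in reversed time to $f^nS$. By Cauchy's estimate together with (a) and (c), we have $\Phi\ge1-5\e$ on the ball $S_0=B(z,c\tau e^{-\eta n})\subset P_n(1/2)$. Its volume is at least $e^{-5\eta n}$.

\medskip
\noindent\textbf{Step 1: many vertical crossings.}
With $\gamma_w$ as in \eqref{eq:vert}, let $a(w)$ be the area of $\gamma_w^{-1}(f^nS_0)\subset\D_\kappa$. By Fubini's theorem, the integral of $a$ over $\D_R$ equals $c|\delta|^{2n}\vol S_0$.

Suppose $a(w)>0$. Cover $\gamma_w^{-1}(f^nS)\cap\overline{\D}_{1/2}$ by at most $e^{\eta n}$ disks, using Proposition \ref{prop:cover} for $f^{-1}$. One of them contains a point $t_0\in\gamma_w^{-1}(f^nS_0)$ and has radius $\varrho$ with $\pi\varrho^2\ge a(w)e^{-\eta n}$. The function $u=d^nG^-\circ\gamma_w$ is less than $1/2$ at $t_0$, less than $1$ on $D(t_0,\varrho)$, and at least $1$ at $t_1=\kappa$. Apply Lemma \ref{lem:sweep} for $f^{-1}$, with $v=\Phi\circ f^{-n}\circ\gamma_w$ and with $5\e$ in place of $\e$. We obtain $k(w)\le C\eta n$ and a univalent map $h_w$ such that
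\[
f^{-n-k(w)}\gamma_w(h_w(y))=[\xi_w(y),y],\qquad|h_w'(0)|^2\ge a(w)e^{-C\eta n},
\]
where the right side of the first equation is a vertical crossing. By (c), each point $\zeta$ of this crossing satisfies
\begin{equation}\label{eq:oncross}
f^{k(w)}\zeta\in P_n(b),\qquad\Phi(f^{k(w)}\zeta)\ge1-81\e,\qquad d^{n+k(w)}G^+(\zeta)<b/2.
\end{equation}

Let $V_k$ be the closure of $\{[\xi_w(y),y]:k(w)=k,\ |y|\le1/2\}$. The set $h_w(\D_{1/2})$ has area at least $c|h'_w(0)|^2$. Integrating over $w$ gives
\[
\sum_{k\le C\eta n}|\delta|^{2(n+k)}\vol V_k\ \ge\ e^{-C\eta n}|\delta|^{2n}\vol S_0.
\]
Since $|\delta|\le1$, there is $k\le C\eta n$ with $\vol V_k\ge e^{-C\eta n}$. We fix this $k$ and put
\[
\Theta=\Lambda^{2k}e^{\eta n}\le e^{C\eta n},\qquad N=n+k-k_0.
\]

At some height $|y|\le1/2$, the closure of $\{\xi_w(y):k(w)=k\}$ has area at least $e^{-C\eta n}$. So we can select more than $\Theta$ of these crossings that are $e^{-C\eta n}$-separated at this height. They are disjoint, because $f^{n+k}$ sends them into distinct vertical lines. Thus $-\log|\xi_w-\xi_{w'}|$ is positive and harmonic on $\D_2$. By Harnack's inequality, after increasing $C$, the selected crossings are $e^{-C\eta n}$-separated at every height $|y|\le1/2$.

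\medskip
\noindent\textbf{Step 2: a horizontal crossing from each graph.}
Let $\omega\in\cH$ and $\gamma(t)=[t,\omega(t)]$. Both $\omega$ and the $\xi_w$ have derivative at most $1/2$ on $\D_{1/2}$. Hence the selected crossings meet $\gamma$ at more than $\Theta$ parameters in $\D_\kappa$, and these are $e^{-C\eta n}$-separated. By \eqref{eq:oncross} and Proposition \ref{prop:cover}, two of them lie in the same covering disk. Call one of them $t_0$. The disk has radius $\varrho\ge e^{-C\eta n}$.

By \eqref{eq:oncross}, the function $u=d^NG^+\circ\gamma$ is less than $1/2$ at $t_0$, and so it is less than $1$ on $D(t_0,\varrho)$. Also $u(t_*)\ge1$ because $n$ is large, and $f^k\gamma$ maps $\{u<1\}$ into $P_n(b)$. Apply Lemma \ref{lem:sweep} with $v=\Phi\circ f^k\circ\gamma$ and with $81\e$ in place of $\e$.

We obtain numbers $\varrho_*\ge e^{-C\eta n}$ and $k_*\le C\eta n$, \emph{independent of $\omega$}, with the following property. For each $\omega\in\cH$ there are $N_\omega\in[N,N+k_*]$ and a univalent map $h_\omega:\D_2\to\D$ with $|h'_\omega(0)|\ge\varrho_*$, such that $f^{N_\omega}\circ\gamma\circ h_\omega$ is a horizontal crossing. Since $16\cdot81+1<2000$, we also have
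\begin{equation}\label{eq:inS}
f^k[t,\omega(t)]\in S\qquad\text{for }t\in h_\omega(\D_2).
\end{equation}

\medskip
\noindent\textbf{Step 3: one of these crossings persists on a tube.}
Choose $m\le C\eta n$ with $2^m\ge n\Theta/\varrho_*^2$, and consider the $2^m$ graphs $\omega=\omega_I$, $I\in\{0,1\}^m$. Put $\sigma_1=\frac12\theta^m\Lambda^{-k_*}\ge e^{-C\eta n}$. Call a point $t\in h_\omega(\D_2)$ \emph{bad} for $\omega$ if
\[
\big|f^{N_\omega}[t,\omega(t)+y]-f^{N_\omega}[t,\omega(t)]\big|>1\qquad\text{for some }|y|<\sigma_1.
\]

Fix $t$, and apply Proposition \ref{prop:cover} to the vertical disk $y\mapsto[t,y]$. By \eqref{eq:inS}, the points $\omega(t)$ with $t\in h_\omega(\D_2)$ lie in at most $\Theta$ covering disks. If $\omega(t)$ lies in a disk of radius at least $\theta^m/2$, the Schwarz lemma bounds the above displacement at time $N$ by $\Lambda^{-k_*}$, so $t$ is not bad for $\omega$. By \eqref{eq:sep}, each smaller disk contains at most one of the points $\omega(t)$. Thus $t$ is bad for at most $\Theta$ graphs. Integrating over $t\in\D$, we find one graph $\omega=\omega_I$ whose bad set has area at most $\pi\varrho_*^2/n$.

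For this graph put $h=h_\omega$, and expand
\[
F(x,y)=f^{N_\omega}[h(x),\omega(h(x))+y]=\sum_{i\ge0}F_i(x)y^i.
\]
For $i\ge1$ the function $\frac1i\log|F_i|$ is subharmonic. It is at most $Cn$ everywhere, by the Lipschitz bound for $f$ and Cauchy's estimate. It is at most $\log(1/\sigma_1)$ when $h(x)$ is not bad. By Koebe's theorem, the remaining points $x\in\D_{7/4}$ have area at most $C/n$. The sub-mean value inequality therefore gives
\[
\frac1i\log|F_i(x)|\le\log\frac1{\sigma_1}+C\qquad\text{for }|x|\le3/2.
\]
Hence $F(x,y)\in\mathbb B$ for $|x|\le3/2$ and $|y|\le\sigma:=c\sigma_1$.

Finally, append $m'\le C\eta n$ zeros to the word $I$, where $2^{-m'}\le c_0\sigma$. The resulting transform maps all of $\cH$ to within $c_0\sigma$ of $\omega_I$. Lemma \ref{lem:close} now gives $\chip\le C\eta$.
\end{proof}

\section{Measures with a zero exponent}\label{sec:zero}

In this section we remove the second hypothesis of Theorem \ref{thm:escape} for dissipative maps.

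\begin{theorem}\label{thm:zero}
If $f$ is dissipative and some ergodic measure $\nu$ on $J$ has $\chi(\nu)=0$, then $\chip=0$.
\end{theorem}

Dujardin \cite{D} proved that such a measure is supported in the closure of the saddles. Here we need to control their multipliers.

\begin{lemma}\label{lem:slow}
Let $\nu$ be ergodic and $\eta>\max(\chi(\nu),0)$. Let $q\in K$ be a point whose forward empirical measures converge to $\nu$. There are $0<\tau\le\tau_0$ and $c_1>0$ with the following property. If $0\le i\le j$ and $|f^{l-i}\zeta-f^lq|\le\tau/2$ for $i\le l\le j$, then
\[
f^{j-i}B(\zeta,c_1e^{-\eta j})\subset B(f^jq,\tau).
\]
\end{lemma}

\begin{proof}
Choose $L$ such that $\psi=\frac1L\log^+\|Df^L\|$ has $\int\psi\,d\nu<\eta$. Along an orbit segment in $\mathbb B$, the logarithm of the norm of the derivative is at most the Birkhoff sum of $\psi$ plus a constant depending on $L$. Since $\psi$ is nonnegative and continuous, for small $\tau$ the derivative along any segment that $\tau$-shadows a part of $q,\dots,f^jq$ is at most a constant times $e^{\eta j}$. The claim follows by induction on $l$ from the mean value inequality.
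\end{proof}

Now let $f$ and $\nu$ be as in Theorem \ref{thm:zero}. The exponents of $\nu$ are $0$ and $\log|\delta|<0$, so a typical point $z$ has a local strong stable manifold. The function $G^-$ vanishes at $z$. It does not vanish identically on this disk, because the backward derivatives along it are unbounded. Hence the disk meets $W^u(p)$ transversally. After iterating backward, we have a typical point $z$ and a point
\[
q=[x_0,0],\qquad|x_0|<1/4,
\]
at which the strong stable manifold of $z$ crosses $W^u_{\rm loc}(p)$ transversally. In particular $|f^nq-f^nz|\le|\delta|^{n-o(n)}$, and Lemma \ref{lem:slow} applies to $q$ for every $\eta>0$. The next argument is in the spirit of \cite{D}.

\begin{lemma}\label{lem:nonnormal}
No neighborhood of $q$ in $W^u_{\rm loc}(p)$ is contained in $K^+$.
\end{lemma}

\begin{proof}
Otherwise the maps $\varphi_n(x)=f^n[x,0]$ are uniformly bounded on a disk $\Delta$ centered at $x_0$. In this proof, constants may depend on $q$ and $\Delta$.

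Let $S_n=\log\|Df^n|_{E^c}\|$, where $E^c$ is the Oseledets line of exponent $0$. In Lyapunov charts along the orbit of $z$, the derivative at $f^nq$ differs from a diagonal matrix by an exponentially small error. By transversality, the slope of $\varphi_n'(x_0)$ relative to $E^c$ tends to $0$ exponentially. Thus $\log|\varphi_n'(x_0)|=S_n(z)+O(1)$. It follows that $g=\sup_{n\ge0}S_n$ is finite at the typical point $z$, and hence almost everywhere.

The function $\psi=g-g\circ f-S_1$ is nonnegative, and $S_n=g-g\circ f^n-\sum_{j<n}\psi\circ f^j$. Divide by $n$ and let $n\to\infty$ along returns to a set where $g$ is bounded. This gives $\psi=0$ almost everywhere. Consequently $|\varphi_n'(x_0)|\ge c$ for a set of $n$ of positive density. From this set choose $n_1<n_2<\cdots$, with $n_1$ large and $1.2\,n_i\le n_{i+1}\le1.5\,n_i$.

Fix $0<\eta<\frac1{20}\log(1/|\delta|)$, with $\tau$ as in Lemma \ref{lem:slow}. Shrink $\Delta$, independently of $n_1$, so that on $\Delta$ we have $|\varphi_n-f^nq|\le\tau/2$ and $|\varphi'_n|,|\varphi''_n|\le C$ for all $n$, and $|\varphi'_{n_i}|\ge c$.

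Suppose that $|f^{n_i}\zeta-\varphi_{n_i}(x_i)|\le\rho_i:=|\delta|^{n_i/2}$ for some $x_i\in\Delta$. By Lemma \ref{lem:slow}, the first and second derivatives of $f^{n_{i+1}-n_i}$ on $B(\varphi_{n_i}(x_i),\rho_i)$ are $O(e^{\eta n_{i+1}})$ and $O(e^{2\eta n_{i+1}})$. This map sends $\varphi'_{n_i}(x_i)$ to $\varphi'_{n_{i+1}}(x_i)$ and has Jacobian $\delta^{n_{i+1}-n_i}$. So it multiplies normal components by $O(|\delta|^{n_{i+1}-n_i})$. Absorbing the tangential component into the parameter, we find $x_{i+1}$ with $|x_{i+1}-x_i|\le Ce^{\eta n_{i+1}}\rho_i$ and
\[
|f^{n_{i+1}}\zeta-\varphi_{n_{i+1}}(x_{i+1})|\le C\big(|\delta|^{n_{i+1}-n_i}\rho_i+e^{2\eta n_{i+1}}\rho_i^2\big)\le\rho_{i+1}.
\]
Starting from $x_1=x_0$, the points $x_i$ remain in $\Delta$ if $n_1$ is large. Therefore $B(f^{n_1}q,\rho_1)\subset K^+$. But this open ball contains the point $f^{n_1}z\in J^+$, a contradiction.
\end{proof}

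We will use the cross theorem of Bernstein and Siciak in the following form \cite{Si,JP}. For $i=1,2$, let $A_i$ be a regular compact subset of a disk $U_i$, with relative extremal function $w_i$, equal to $0$ on $A_i$ and $1$ on $\partial U_i$. If a holomorphic function on $U_1\times U_2$ is bounded by $M$ on $(A_1\times U_2)\cup(U_1\times A_2)$, then it is bounded by $M$ on $\{w_1+w_2<1\}$. Recall also that the relative extremal function of a uniformly perfect set is H\"older continuous (see \cite{GM}).

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Let $0<\eta\le1$, and take $\tau,c_1$ from Lemma \ref{lem:slow}. Let $n_0$ be large, and put $\rho=e^{-2\eta n_0}$. For $j\ge n_0$ set
\[
\rho_j=\rho\Big(1+\frac1j\Big),\qquad m_j=\Big\lceil\frac{2\eta j}{\log(1/|s|)}\Big\rceil,\qquad E_j=s^{m_j}E.
\]
The sets $E_j$ decrease and contain $0$. Consider the condition
\begin{equation}\label{eq:survive}
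d^jG^+[x,y]<1\qquad\text{for }|x-x_0|\le\rho_j,\ y\in E_j.
\end{equation}
It holds for $j=n_0$ by Lemma \ref{lem:slow}, and it fails for some $j$ by Lemma \ref{lem:nonnormal}. Choose $n\ge n_0$ such that it holds for $n$ and fails for $n+1$, and write $m=m_n$. Then there is a point $[x_1,y_1]$ with
\[
|x_1-x_0|\le\rho_{n+1},\qquad y_1\in E_n,\qquad d^nG^+[x_1,y_1]\ge1/d.
\]
Let $\rho_{n+1}<\rho''<\rho'<\rho_n$ be equally spaced, so that the gaps are comparable to $\rho/n^2$.

We first find a tube around the line $\{y=y_1\}$. By \eqref{eq:survive} and the Schwarz lemma, the points $[x,0]$ with $|x-x_0|\le c\tau\rho$ follow $q$ within $\tau/2$ up to time $n$. Since $|s|^m\le e^{-2\eta n}$, Lemma \ref{lem:slow} gives $f^n[x,y]\in\mathbb B$ for these $x$ and all $|y|<|s|^m$. Apply the cross theorem to linear functionals of $f^n$, with
\[
A_1=\overline D(x_0,c\tau\rho)\subset U_1=D(x_0,\rho_n),\qquad A_2=E_n\subset U_2=\D_{|s|^m}.
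\]
For large $n$ we have $w_1\le1-n^{-3}$ on $D(x_0,\rho')$. Since $E$ is uniformly perfect, we conclude that
\begin{equation}\label{eq:tube}
f^n[x,y]\in\mathbb B\qquad\text{for }|x-x_0|<\rho',\quad|y-y_1|\le|s|^mn^{-C}.
\end{equation}

Next we find a crossing on this line. Let $u(x)=d^nG^+[x,y_1]$, and let $\bar u(r)$ be its mean on the circle $|x-x_0|=r$. As $u(x_1)\ge1/d$, the Poisson formula gives $\bar u(\rho'')\ge c/n^2$. By Lemma \ref{lem:slow} and the Schwarz lemma, $f^n[x_0,y_1]$ is exponentially close to $f^nq\in K$. So H\"older continuity and \eqref{eq:survive} give $\bar u(\rho n^{-3/\beta})\le Cn^{-3}$. Jensen's formula now yields $\lambda_u(D(x_0,\rho''))\ge n^{-3}$.

Cover $D(x_0,\rho'')$ by $Cn^4$ disks of radius $c\rho/n^2$ whose doubles lie in $D(x_0,\rho')$. One of them has mass at least $n^{-8}$. Lemma \ref{lem:capture} gives $k\le C\log n$ and a univalent map $h:\D_2\to D(x_0,\rho')$ with
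\[
|h'(0)|\ge\rho n^{-C}\ge e^{-3\eta n},
\]
such that $x\mapsto f^{n+k}[h(x),y_1]$ is a horizontal crossing. Shrinking the tube \eqref{eq:tube} by the factor $c\Lambda^{-k}$, we see that $f^{n+k}[h(x),y_1+y]\in\mathbb B$ for $|y|\le\sigma:=|s|^mn^{-C}$.

Finally, write $y_1=s^me$ with $e\in E$, and let $I$ consist of the first $m$ symbols of $e$. Then $|T_I\omega(0)-e|\le2^{-m}$ for all $\omega\in\cH$. By \eqref{eq:straight},
\[
|T_0^mT_I\omega-y_1|\le C|s|^m\vartheta^m\le c_0\sigma,
\]
since $m\ge c\eta n$ and $n$ is large. Lemma \ref{lem:close}, with $\omega_*\equiv y_1$, gives $\chip\le C\eta$. As $\eta$ was arbitrary, $\chip=0$.
\end{proof}

\section{Characterization by the Green function}\label{sec:char}

We now prove Theorem \ref{thm:1}. An ergodic measure on $J$ has $\chi(\nu)\ge0$, since typical points of a measure with two negative exponents lie in $\Int K^+$. Thus $(i)$ implies both hypotheses of Theorem \ref{thm:escape}. This follows from Theorem \ref{thm:zero} when $|\delta|<1$, and from the added requirement when $|\delta|=1$. Let $\eta$ and $\cN$ be given by Theorem \ref{thm:escape}.

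\medskip
\noindent$(i)\Rightarrow(iii)$. A fixed iterate of $f$ maps a given compact set into $\{G^-<1/4\}$. So it suffices to treat points $z\in\cB(1/4)$ for which $G^+(z)>0$ is small. Choose $n$ with $\frac1{8d}\le d^nG^+(z)<\frac18$. Since $\cN\cup\Int K^+$ is a neighborhood of $K$, we have $f^jz\in\cN$ for all but a bounded number of indices $j\in[0,n]$. If $\dist(z,K^+)\ge2e^{-\eta n}$, Harnack's inequality gives $G^+\le3G^+(z)$ on $B(z,e^{-\eta n})$. This ball then lies in $P_n(1/2)$, contrary to Theorem \ref{thm:escape}. Hence $(iii)$ holds with $\alpha=\log d/\eta$.

\medskip
\noindent$(iii)\Rightarrow(iv)$. Here constants may depend on $X$ and on the constants in $(iii)$. Let $\zeta\notin K^+$ be close to $X$, and put $\rho=\dist(\zeta,K^+)$. We claim that
\begin{equation}\label{eq:gain}
\max_{\overline B(\zeta,2\rho)}G^+\ge(1+c)G^+(\zeta).
\end{equation}
We may suppose that the maximum is at most $2G^+(\zeta)$. Choose $n$ with $1/d\le d^nG^+(\zeta)<1$. Then $f^n$ maps $B(\zeta,2\rho)$ into a fixed bounded set. By Cauchy's estimate, $G^+\le G^+(\zeta)/2$ on a ball of radius $c\rho$ about a nearest point of $K^+$. The sub-mean value inequality on $B(\zeta,2\rho)$ gives \eqref{eq:gain}.

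Now let $z\in X$ and let $t>0$ be small. Start from a point outside $K^+$ arbitrarily close to $z$, and apply \eqref{eq:gain} repeatedly until $G^+\ge t$. By $(iii)$, the lengths of the steps are bounded by a geometric series with sum at most $Ct^{1/\alpha}$. This proves $(iv)$.

\medskip
\noindent$(iv)\Rightarrow(ii)$. Let $\nu$ be an ergodic measure on $J$, let $z$ be typical for $\nu$, and let $\chi>\max(\chi(\nu),0)$. By Lemma \ref{lem:slow}, $G^+\le d^{-n}$ on $B(z,c_1e^{-\chi n})$ for all $n$. So $(iv)$ forces $\alpha\chi\ge\log d$. Hence $\chi(\nu)\ge\log d/\alpha$.

\medskip
\noindent$(ii)\Rightarrow(i)$. Every saddle orbit carries an ergodic measure on $J$, so $\chip>0$. The added requirement for $|\delta|=1$ is immediate. \qed

\section{Consequences of Theorem \ref{thm:1}}\label{sec:cons}

\begin{proof}[Proof of Theorem \ref{thm:2}$(i)$]
Let $z\in\Int K^+$. After we replace $z$ by an iterate, a fixed ball about $z$ lies in $P_n(1/2)$ for every $n$. By Theorem \ref{thm:escape},
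\begin{equation}\label{eq:leave}
f^jz\notin\cN\quad\text{for infinitely many }j\ge0.
\end{equation}
So the orbit of $z$ accumulates on $K\setminus\cN$. This is a compact subset of $\Int K^+$, and it meets only finitely many components. Since $f$ permutes the components of $\Int K^+$, it follows that they are finite in number, and that each is periodic and recurrent.

Let $\Omega$ be such a component, of period $m$, and suppose that it is not contained in the basin of a sink. The set $Y=(K\cap\Omega)\setminus\bigcap_{0\le j<m}f^{-j}\cN$ is compact in $\Omega$. We use the classification of recurrent components in \cite{BS2}. If $|\delta|<1$, then $\Omega$ contains a closed submanifold, a disk or an annulus, on which $f^m$ is conjugate to an irrational rotation. An invariant circle near one of its ends lies in $K$ and avoids $Y$. If $|\delta|=1$, then $\Omega\subset K$, and $f^m$ generates a relatively compact group of automorphisms of $\Omega$. The orbit of $Y$ under this group is relatively compact in $\Omega$, so some orbit avoids $Y$. In both cases a point of $\Omega$ has its entire orbit in $\cN$, contradicting \eqref{eq:leave}.
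\end{proof}

For the second part we use mean porosity, following \cite{KR} and \cite{PR}.

\begin{proof}[Proof of Theorem \ref{thm:2}$(ii)$]
Let $X\subset J^+$ be compact; constants may now depend on $X$. For $z\in X$ let $M_j$ be the maximum of $G^+$ on $\overline B(z,2^{-j})$. Then $c2^{-\alpha j}\le M_j\le C2^{-\beta j}$. Hence for large $m$ there are at least $m/3$ indices $j<m$ with $M_j<1$ and $M_j\le4^{\alpha+1}M_{j+1}$.

For such an index, choose $n$ with $1/d\le d^nM_j<1$. The map $f^n$ is uniformly bounded on $B(z,2^{-j})$, and $G^+\circ f^n\ge c$ at some point of $\overline B(z,2^{-j-1})$. By Cauchy's estimate, this point is at distance at least $c2^{-j}$ from $K^+$. It therefore lies in a Whitney cube $W$ of $\C^2\setminus K^+$ with side comparable to $2^{-j}$, and a fixed dilate $C_1W$ contains $B(z,2^{-j})$.

Let $\Psi=\sum\mathbf 1_{C_1W}$, summed over the distinct Whitney cubes that arise from points of $X$. They all lie in a fixed ball. On the $2^{-m}$-neighborhood of $X$ we have $\Psi\ge cm$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. Since the cubes are disjoint, for $\psi\ge0$ and $t\ge2$ we have
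\[
\int\Psi\psi\le C\sum_W\int_W\mathcal M\psi\le Ct\,\|\psi\|_{t/(t-1)}.
\]
So $\|\Psi\|_t\le Ct$, and $e^{c\Psi}$ is locally integrable for some $c>0$. The $2^{-m}$-neighborhood of $X$ thus has volume at most $Ce^{-cm}$, which bounds the upper box dimension of $X$ away from $4$.
\end{proof}

Finally, because condition $(i)$ involves only multipliers, it propagates through the weakly stable families of \cite{DL}, in which every saddle persists.

\begin{corollary}
Let $(f_\lambda)$ be a weakly stable holomorphic family of dissipative maps over a connected manifold. If one member has $\chip>0$, then the conclusions of Theorem \ref{thm:2} hold for every member.
\end{corollary}

\begin{proof}
Locally in the parameter, the exponent of each saddle is a positive pluriharmonic function. By Harnack's inequality, $\chip$ is either positive everywhere or zero everywhere.
\end{proof}

\end{document}
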